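\documentclass{article}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\DeclareMathOperator{\dist}{dist}
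\DeclareMathOperator{\re}{Re}

\title{Pair correlations of finite Bernoulli convolutions\\ and inhomogeneous self-similar sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Benjamini and Solomyak conjectured that, for almost every $\lambda\in(1/2,1)$, the $2^n$ sums $\sum_{j<n}u_j\lambda^j$ with $u_j\in\{0,1\}$ have about as many pairs at distance of order $2^{-n}$ as a random set has. We prove this, with the exact Poisson constant, for almost every $\lambda\in(1/2,0.668)$. For almost every $\lambda\in(1/2,1)$ we prove the same asymptotic formula after an exponentially small proportion of the sums has been discarded.

Two consequences hold almost everywhere on the whole interval $(1/2,1)$. The inhomogeneous Bernoulli convolution of Baker, Fraser and M\'ath\'e has box dimension $\log(4\lambda)/\log 2$, and we determine its covering numbers up to a constant factor. Also, Khintchine's theorem holds for expansions in base $1/\lambda$ with arbitrary approximating functions, which proves a conjecture of Baker.
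\end{abstract}

\section{Finite Bernoulli convolutions}

Let $\lambda\in(1/2,1)$ and consider the overlapping iterated function system formed by $S_0(x)=\lambda x$ and $S_1(x)=\lambda x+1-\lambda$. The images of the origin under compositions of length $n$ make up the set
\[
A_n(\lambda)=\Big\{(1-\lambda)\sum_{j=0}^{n-1}u_j\lambda^j \ :\ u\in\{0,1\}^n\Big\}\subset[0,1],
\]
which has $2^n$ elements when $\lambda$ is transcendental. As $n\to\infty$ these points equidistribute with respect to the Bernoulli convolution $\nu_\lambda$. Solomyak \cite{Sol} proved that $\nu_\lambda$ has a density $f_\lambda\in L^2$ for almost every $\lambda$.

The measure $\nu_\lambda$ describes $A_n(\lambda)$ down to the scale $\lambda^n$, and a great deal is now known there; see \cite{Hoc,Shm,Var} and the recent proofs of the exact overlaps conjecture \cite{KK,OAI}. The mean spacing of $A_n(\lambda)$ is the much smaller number $2^{-n}$, and several natural problems are decided at this finer scale.

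One of them is the box dimension of inhomogeneous self-similar sets. Let $S_0$ and $S_1$ act on the plane, contracting the second coordinate by $\lambda$, and take the condensation set $C=\{0\}\times[0,1]$. The inhomogeneous attractor is
\begin{equation}\label{comb}
F_C^\lambda=\big([0,1]\times\{0\}\big)\ \cup\ \bigcup_{n\ge0}A_n(\lambda)\times[0,\lambda^n].
\end{equation}
Baker, Fraser and M\'ath\'e \cite{BFM} used these sets to show that overlaps can push the box dimension of an inhomogeneous attractor above the dimensions of both the homogeneous attractor and the condensation set. Their upper bound $\log(4\lambda)/\log2$ is attained if a good proportion of $A_n(\lambda)$ is separated at scale $2^{-n}$. A second problem of this kind is the analogue of Khintchine's theorem in which the rationals are replaced by the sets $A_n(\lambda)$ \cite{Bak1}.

In this paper we compute the pair correlation of $A_n(\lambda)$ at the scale $2^{-n}$ and use it to solve both problems for almost every $\lambda\in(1/2,1)$. Section~\ref{results} contains the statements and the proofs of the two applications. Section~\ref{riesz} contains the main new tool, a decomposition of Riesz products which turns estimates for the average over $\lambda$ into estimates for almost every $\lambda$. The averages are estimated in Sections~\ref{moments} and~\ref{slow}, and the main theorem is proved in Section~\ref{mainproof}.

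\subsection{Earlier results on the spacing of $A_n(\lambda)$}

For a finite set $E\subset\R$ and $s>0$ put
\[
\cR_n(E,s)=2^{-n}\,\#\big\{(x,y)\in E^2\ :\ 0<|x-y|\le s2^{-n}\big\}.
\]
If $E$ consists of $2^n$ independent samples from a density $f\in L^2$, then the expectation of $\cR_n(E,s)$ tends to $2s\norm{f}_2^2$. We call this the Poisson value. Benjamini and Solomyak \cite{BS} found numerical evidence that $A_n(\lambda)$ typically behaves like such a sample. In the form recorded in \cite[Section 2]{BFM}, their conjecture is that for almost every $\lambda\in(1/2,1)$ there are $c_1,c_2>0$ with
\begin{equation}\label{BSconj}
c_1s\ \le\ \cR_n(A_n(\lambda),s)\ \le\ c_2s .
\end{equation}
The count vanishes when $n$ is fixed and $s$ is small, so we read (\ref{BSconj}) as a statement about each fixed $s$ and all large $n$. Benjamini and Solomyak proved estimates on average, in particular
\[
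\int_{1/2}^{0.668}\cR_n(A_n(\lambda),s)\,d\lambda\ \le\ c_3s .
\]
Here $(1/2,0.668)$ is the range in which transversality is available \cite{SS}.

With the Borel--Cantelli lemma, this average gives separation of a good proportion of $A_n(\lambda)$ at scale $n^{-2}2^{-n}$. That is how $\dim_{\mathrm B}F_C^\lambda$ was computed for almost every $\lambda\in(1/2,0.668)$ in \cite[Theorem 2.2]{BFM}. On the same interval, Baker \cite{Bak2,Bak3} obtained Khintchine type theorems for restricted classes of approximating functions. Results with no loss were known when $1/\lambda$ is a Garsia number \cite{BFM,Bak1}, because the whole of $A_n(\lambda)$ is then separated at scale $2^{-n}$ \cite{Gar}. To our knowledge, the upper bound in (\ref{BSconj}) was not known on any set of parameters of positive measure, and neither was the lower bound for small $s$.

\section{Poissonian pair correlation and two applications}\label{results}

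Our main result is the following.

\begin{thm}\label{main}
For Lebesgue almost every $\lambda\in(1/2,1)$ there are $c>0$ and sets $A_n^*\subset A_n(\lambda)$ with $\#A_n^*=2^n-O(2^{(1-c)n})$ such that, as $n\to\infty$,
\begin{equation}\label{poisson}
\cR_n(A_n^*,s)=\big(2\norm{f_\lambda}_2^2+o(1)\big)s+O(2^{-cn})
\end{equation}
uniformly for $s$ in bounded subsets of $(0,\infty)$. For almost every $\lambda\in(1/2,0.668)$ this holds with $A_n^*=A_n(\lambda)$.
\end{thm}

The proof occupies Sections~\ref{riesz}--\ref{mainproof}. The theorem gives (\ref{BSconj}) in asymptotic form on $(1/2,0.668)$, and the lower bound in (\ref{BSconj}) on $(1/2,1)$. For $\lambda>0.668$ it gives the upper bound only for $A_n^*$, since we do not control pairs involving the discarded points. This makes no difference to the applications, which use the first part of the next corollary.

\begin{cor}\label{separated}
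For almost every $\lambda\in(1/2,1)$ there are $s,c'>0$ such that, for all large $n$,
\begin{itemize}
\item[(i)] $A_n(\lambda)$ contains a set $B_n$ of at least $2^{n-1}$ points whose mutual distances exceed $s2^{-n}$;
\item[(ii)] there is a polynomial $P$ of degree less than $n$, with coefficients in $\{-1,0,1\}$, such that $0<|P(\lambda)|\le2^{-(1+c')n}$.
\end{itemize}
\end{cor}

\begin{proof}
For (i), take $s=(10\norm{f_\lambda}_2^2)^{-1}$. For large $n$, at most $2^n/4$ points of $A_n^*$ lie within $s2^{-n}$ of another point of $A_n^*$, and we remove them. For (ii), note that (\ref{poisson}) is positive when $s=2^{-cn/2}$ and $n$ is large.
\end{proof}

Part (ii) improves the bound $O(2^{-n})$ of the pigeonhole principle by an exponential factor. Our first application concerns the sets (\ref{comb}). Let $N_\delta(E)$ be the number of squares of the $\delta$-mesh that meet $E$.

\begin{thm}\label{box}
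For almost every $\lambda\in(1/2,1)$ the quantity $\delta^{\log(4\lambda)/\log2}N_\delta(F_C^\lambda)$ is bounded away from $0$ and $\infty$ for $\delta\in(0,1)$. In particular,
\[
\dim_{\mathrm B}F_C^\lambda=\frac{\log(4\lambda)}{\log2}.
\]
\end{thm}

Thus the planar upper bound in \cite[Section 4]{BFM} is attained for almost every value of the similarity dimension in $(1,\infty)$. The order of growth of the covering numbers is new even in the transversality range, where the method of \cite{BFM} does not give it.

Our second application was conjectured by Baker \cite{Bak1}; see also \cite{Bak2}. In his terminology, it says that almost every $\beta=1/\lambda\in(1,2)$ is \emph{approximation regular}. For $\Psi:\mathbb N\to[0,\infty)$ let
\[
\mathcal W_\lambda(\Psi)=[0,1]\cap\limsup_{n\to\infty}\big(A_n(\lambda)+[0,\Psi(n)]\big).
\]

\begin{thm}\label{khintchine}
Almost every $\lambda\in(1/2,1)$ has the following property. For every $\Psi:\mathbb N\to[0,\infty)$, the set $\mathcal W_\lambda(\Psi)$ has Lebesgue measure $0$ if $\sum_n2^n\Psi(n)<\infty$, and Lebesgue measure $1$ otherwise.
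\end{thm}

Almost sure results on pair correlation are usually proved by bounding a variance, as in \cite{RS}. Here that would mean counting pairs of polynomials with a common approximate root. We avoid this and use only first moments.

The last $b$ digits enter the pair correlation through a Riesz product on the torus $\T^b$. We split this product into a part whose Fourier coefficients have a small sum and a part which is small in $L^1$. The first part is handled by the triangle inequality. The second is replaced by a positive majorant, after which its average over $\lambda$ can be computed directly. This requires points of $A_n(\lambda)$ which are close together to move apart quickly as $\lambda$ varies. Outside the transversality range some pairs may fail to do so, and we use a Kakeya estimate of Zahl \cite{Zahl} to show that few points belong to such pairs.

\subsection{Notational remark}

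We write $A\lesssim B$ or $A=O(B)$ when $|A|\le CB$ for a constant $C$, and $A\asymp B$ when $A\lesssim B\lesssim A$. Constants may depend on data that have been fixed, such as a set of parameters or an exponent, but not on scales, words or lengths of words. Estimates involving a length $m$ or $n$ are asserted when that length is large. Lebesgue measure is $\Leb$, and $|I|$ is the length of an interval $I$. We put $e(x)=e^{2\pi ix}$ and $\widehat h(\xi)=\int h(x)e(-\xi x)\,dx$.

\subsection{Proof of Theorem \ref{box}}

Let $\lambda$ and $s$ be as in Corollary~\ref{separated}. Given a small $\delta$, let $n$ be the largest integer with $s2^{-n}\ge\delta$. No square of the mesh meets two of the segments in $B_n\times[0,\lambda^n]$, so
\[
N_\delta(F_C^\lambda)\gtrsim 2^n\lambda^n/\delta\asymp(4\lambda)^n .
\]
In the other direction, $F_C^\lambda$ is covered by the rectangle $[0,1]\times[0,\lambda^n]$ and the segments of levels $j<n$ in (\ref{comb}). Hence
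\[
N_\delta(F_C^\lambda)\lesssim\lambda^n\delta^{-2}+\sum_{j<n}(2\lambda)^j\delta^{-1}\asymp(4\lambda)^n .
\]
Since $2^{-n}\asymp\delta$, the theorem follows. \qed

\subsection{Proof of Theorem \ref{khintchine}}

The convergence case is the Borel--Cantelli lemma. For divergence we use a second moment argument, as Baker did for Garsia numbers \cite{Bak1}. Let $\lambda$, $s$ and $B_n$ be as in Corollary~\ref{separated}, and put $\psi(n)=\min\{\Psi(n),s2^{-n-1}\}$. The series $\sum2^n\psi(n)$ still diverges.

For large $n$ let $E_n=B_n+[0,\psi(n)]$, so that $\Leb(E_n)\ge2^{n-1}\psi(n)$. If $m<n$, each interval of $E_m$ meets at most $2^n\psi(m)/s+2$ intervals of $E_n$. Therefore
\[
\Leb(E_m\cap E_n)\le\frac4s\,\Leb(E_m)\Leb(E_n)+2^{m-n+2}\Leb(E_n).
\]
The Kochen--Stone form of the Borel--Cantelli lemma gives $\Leb(\mathcal W_\lambda(\Psi))\ge s/4$, a bound which does not depend on $\Psi$.

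For $u\in\{0,1\}^j$ let $S_u$ be the corresponding composition of $S_0$ and $S_1$. It is an increasing contraction which sends $A_n(\lambda)$ into $A_{n+j}(\lambda)$, so it sends $\mathcal W_\lambda(\Psi(\cdot+j))$ into $\mathcal W_\lambda(\Psi)$. Thus $\mathcal W_\lambda(\Psi)$ fills a proportion at least $s/4$ of every interval $S_u([0,1])$. For each $j$ these intervals cover $[0,1]$. The complement of $\mathcal W_\lambda(\Psi)$ in $[0,1]$ therefore has no Lebesgue density points, and is null. \qed

\section{A decomposition of Riesz products}\label{riesz}

For a trigonometric polynomial $U$ on $\T^b=\R^b/\Z^b$ write $\norm{U}_A=\sum_{Q\in\Z^b}|\widehat U(Q)|$. Consider the Riesz product
\[
W(\theta)=\prod_{j=1}^b(1+\cos2\pi\theta_j).
\]
Its Fourier coefficients count differences of words:
\begin{equation}\label{What}
\widehat W(Q)=2^{-b}\,\#\big\{(u,v)\in\{0,1\}^b\times\{0,1\}^b:u-v=Q\big\}.
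\end{equation}
We have $\norm{W}_A=2^b$ and $\norm{W}_1=1$. In Section~\ref{mainproof}, either of these two norms would bound the error in (\ref{poisson}) by a constant. The next proposition shows that splitting $W$ improves both of them exponentially.

\begin{prop}\label{split}
There are absolute constants $\kappa>0$ and $L\in\mathbb N$, $L\ge2$, with the following property. For every $b$ there are trigonometric polynomials $U,V,\Phi$ on $\T^b$, with frequencies in $\{-L,\dots,L\}^b$, such that
\[
W=U+V,\qquad \norm{U}_A\le2^be^{-\kappa b},\qquad |V|\le\Phi,\qquad \int_{\T^b}\Phi\le e^{-\kappa b}.
\]
\end{prop}

The proof is a form of the two-constants theorem of complex analysis. We embed $W$ in a holomorphic family along which the $A$-norm changes to first order, while the $L^1$ norm does not.

\begin{proof}
For $w\in\mathbb C$ put $W_w(\theta)=\prod_j\big(1+(1+w)\cos2\pi\theta_j\big)$. For $t\in\T$, the expression
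\[
|w|^{-1}\Big(|1+(1+w)\cos2\pi t|-(1+\cos2\pi t)-\re(w)\cos2\pi t\Big)
\]
has modulus at most $2$, and tends to $0$ as $w\to0$ unless $t=1/2$. By dominated convergence,
\[
\int_\T|1+(1+w)\cos2\pi t|\,dt=1+o(|w|).
\]
Fix $\eps\in(0,1/8]$ such that this integral is at most $1+\eps/64$ whenever $|w|=\eps$. The integrands are uniformly Lipschitz in $t$. Adding $\eps/128$ to their Fej\'er means of a large fixed order $L$, we obtain trigonometric polynomials $M_w$, continuous in $w$, with
\[
M_w(t)\ge|1+(1+w)\cos2\pi t|\qquad\text{and}\qquad\int_\T M_w\le1+\eps/32 .
\]

Let $\chi(w)=-w/4+w^2/(16\eps)$, and let $\tau$ be the uniform probability measure on the circle $|w|=\eps$. By the mean value property, $W=U+V$, where
\[
U=\int_{\re w<0}e^{b\chi(w)}W_w\,d\tau(w),\qquad V=\int_{\re w\ge0}e^{b\chi(w)}W_w\,d\tau(w).
\]
If $|w|=\eps$ and $\re w=\eps x$, then $\re\chi(w)=\eps(-x/4+x^2/8-1/16)$.

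For $x\ge0$ this is at most $-\eps/16$. Hence $|V|$ is bounded by
\[
\Phi(\theta)=e^{-b\eps/16}\int\prod_{j=1}^bM_w(\theta_j)\,d\tau(w),
\]
and $\int\Phi\le e^{-b\eps/32}$.

For $x<0$ we use $|1+w|\le1+\eps x+\eps^2/2$, which gives
\[
\norm{W_w}_A=(1+|1+w|)^b\le2^be^{b(\eps x/2+\eps^2/4)} .
\]
Since $\re\chi(w)+\eps x/2\le-\eps/16$ and $\eps^2/4\le\eps/32$, we get $\norm{U}_A\le2^be^{-b\eps/32}$. So we may take $\kappa=\eps/32$.
\end{proof}

\section{Averaging over the parameter}\label{moments}

From now on we drop the factor $1-\lambda$. For a finite or infinite sequence $y=(y_0,y_1,\dots)$ write $X_y(\lambda)=\sum_jy_j\lambda^j$. Let $X$ denote this series when the $y_j$, $j\ge0$, are independent and uniform in $\{0,1\}$, and let $D$ be the difference of two independent copies of $X$. The density of $X(\lambda)$, when it exists, is denoted by $g_\lambda$. Note that $\norm{g_\lambda}_2^2=(1-\lambda)\norm{f_\lambda}_2^2$.

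\subsection{A set of good parameters}

Fix an interval $J=[\lambda_0,\lambda_1]\subset(1/2,1)$, and let $L$ be the constant of Proposition~\ref{split}. We begin with a standard fact about power series.

\begin{lma}\label{remez}
There is an integer $k\ge1$ with the following property. If $F(\lambda)=\sum_jc_j\lambda^j$ with $|c_0|\ge1$ and $|c_j|\le L(j+1)$, then for all $\eps>0$ and all intervals $I\subset J$,
\[
\Leb\{\lambda\in J:|F|\le\eps\}\lesssim\eps^{1/k},\qquad
\Leb\Big\{\lambda\in I:|F|\le\eps\sup_I|F|\Big\}\lesssim\eps^{1/k}|I|,
\]
uniformly in $F$. In particular $\sup_I|F|\gtrsim|I|^k$.
\end{lma}

\begin{proof}
Take $\lambda_1<\varrho<\varrho'<1$. By Jensen's formula, $F$ has a bounded number of zeros in the disc $|z|\le\varrho$, say at most $k$. Let $p$ be the monic polynomial with these zeros. The quotient $F/p$ is uniformly bounded on $|z|\le\varrho'$ by the maximum principle. It has no zeros in $|z|\le\varrho$, and has modulus at least $1$ at the origin. Harnack's inequality gives $|F|\asymp|p|$ on $J$. Both estimates now follow from the Remez inequality for polynomials, together with $\sup_J|p|\gtrsim1$.
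\end{proof}

We record some constants which depend only on $J$:
\[
s_0=\frac{\log2}{\log(1/\lambda_0)}>1,\quad
\gamma=\min\Big\{\frac1{4k^2},\frac{s_0-1}4\Big\},\quad
B=\frac{ks_0+1}{s_0-1},\quad q=\frac{16B}{\gamma}.
\]
Shmerkin \cite{Shm} proved that $g_\lambda\in L^q$, for every finite $q$, for all $\lambda\in(1/2,1)$ outside a set of Hausdorff dimension zero. Fix $M>0$ and let $\Lambda_0=\{\lambda\in J:\norm{g_\lambda}_q\le M\}$. Since $q\ge2$, the density of $D(\lambda)$ is uniformly bounded for $\lambda\in\Lambda_0$. Thus for $\lambda\in\Lambda_0$ and every interval $I$,
\begin{equation}\label{frostman}
\PP(X(\lambda)\in I)\lesssim|I|^{1-1/q}\qquad\text{and}\qquad\PP(D(\lambda)\in I)\lesssim|I| .
\end{equation}
Fix also $\eps_0>0$ and a compact set $\Lambda\subset\Lambda_0\cap(\lambda_0,\lambda_1)$ such that
\begin{equation}\label{density}
\Leb(I\cap\Lambda_0)\ge|I|/2\quad\text{for all intervals $I$ with }\dist(I,\Lambda)\le|I|\le\eps_0 .
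\end{equation}
By Shmerkin's theorem and the Lebesgue density theorem, countably many such sets $\Lambda$ cover almost all of $J$. It therefore suffices to prove Theorem~\ref{main} for almost every $\lambda\in\Lambda$.

The next lemma says that, when $D$ is small, its derivative is unlikely to be small as well. Put $\Lambda_\beta=\{\lambda\in\Lambda_0:\dist(\lambda,\Lambda)\le\beta\}$ for $\beta>0$, and
\[
p_\lambda(t,\beta)=\PP\big(|D(\lambda)|\le t,\ |D'(\lambda)|\le\beta\big).
\]
If $\mu$ is the law of $(X(\lambda),X'(\lambda))$ and $C\ge1$ is fixed, then the Cauchy--Schwarz inequality gives
\begin{equation}\label{doubling}
p_\lambda(C\beta,C\beta)\lesssim\sum_\Gamma\mu(\Gamma)^2\le p_\lambda(\beta,\beta),
\end{equation}
where $\Gamma$ runs over the squares of the $\beta$-mesh.

\begin{lma}\label{jets}
For all small $\beta>0$ and all $0<t\le\beta$,
\[
\int_{\Lambda_\beta}p_\lambda(t,\beta)\,d\lambda\lesssim t\beta^\gamma\log(1/\beta).
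\]
\end{lma}

\begin{proof}
Let $\lambda\in\Lambda_0$ and choose $j$ with $\lambda^j\asymp\beta/\log(1/\beta)$. The terms of degree at least $j$ contribute $O(\beta)$ to $D$ and to $D'$. Conditioning on the earlier terms and using (\ref{frostman}) and (\ref{doubling}), we obtain $p_\lambda(t,\beta)\lesssim t\lambda^{-j}p_\lambda(\beta,\beta)$. So it is enough to show that the random set
\[
Z=\{\lambda\in\Lambda_\beta:|D(\lambda)|\le\beta,\ |D'(\lambda)|\le\beta\}
\]
has expected measure $O(\beta^{1+\gamma})$.

Let $j_0$ be the largest integer with $\lambda_0^{j_0}\ge\beta^{1/4}$. The event that the coefficients of $D$ of degrees $1,\dots,j_0$ all vanish has probability $2^{-j_0}$. By (\ref{frostman}) it contributes
\[
O\big(\beta(2\lambda_0)^{-j_0}\big)=O\big(\beta^{1+(s_0-1)/4}\big).
\]

Outside this event, $D'=j\lambda^{j-1}F$ with $1\le j\le j_0$ and $F$ as in Lemma~\ref{remez}. Put $\alpha=1/(4k)$, and let $I$ be a component of $\{\lambda\in J:|D'|<\beta^{1-\alpha}\}$ which meets $Z$. On $I$ we have $|F|\le\beta^{1/2}$, so $|I|\lesssim\beta^{2\alpha}$. It follows that $|D|\le2\beta$ on $I$, that $\lambda^{j-1}$ varies by a bounded factor on $I$, and that $I$ does not reach the ends of $J$. In particular $\sup_I|D'|=\beta^{1-\alpha}$, and so $|I|\gtrsim\beta^{1-\alpha}$ because $D''$ is bounded. Lemma~\ref{remez} and (\ref{density}) now give
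\[
\Leb(Z\cap I)\lesssim\beta^{\alpha/k}|I|\lesssim\beta^{\alpha/k}\Leb(I\cap\Lambda_0).
\]
Summing over $I$ yields $\Leb(Z)\lesssim\beta^{\alpha/k}\Leb\{\lambda\in\Lambda_0:|D(\lambda)|\le2\beta\}$. By (\ref{frostman}), the right side has expectation $O(\beta^{1+\alpha/k})$.
\end{proof}

\subsection{First moment estimates}

Let $\eta,\sigma\in(0,1/10)$ be small constants, to be chosen in that order. For a large integer $m$ put
\[
\rho=2^{-\eta m},\qquad R=2^{\sigma m+1},\qquad \ell=2^{-\lceil(1-\eta)m\rceil},\qquad
\cQ_m=\{-L,\dots,L\}^{\lfloor\sigma m\rfloor}.
\]
We assume that $\eta$ is so small that $m\lambda_1^m=o(\rho^3)$. For $u,v\in\{0,1\}^m$ and $Q\in\cQ_m$ let
\[
P=P_{u,v,Q}=X_u-X_v+\lambda^mX_Q .
\]
The second derivatives of these polynomials are uniformly bounded on $J$. As is customary in metric Diophantine approximation (see for example \cite{BKM}), we treat separately the case where $P$ and $P'$ are both small.

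\begin{defi}
The triple $(u,v,Q)$ is \emph{trivial} if $u=v$ and $Q=0$. It is \emph{slow at $\lambda$} if it is non-trivial, $|P(\lambda)|\le R2^{-m}$ and $|P'(\lambda)|\le\rho$.
\end{defi}

\begin{defi}
A \emph{cell} of level $m$ is a half open dyadic interval of length $\ell$ which meets $\Lambda$. The union of these cells is $\Omega_m$. A \emph{selection} of level $m$ is a family of sets $G(\lambda)\subset\{0,1\}^m$, $\lambda\in\Omega_m$, which is constant on each cell.
\end{defi}

For a selection $G$ and a function $h$ on $\R$ define
\[
\cC(h,Q)=2^{-m}\sum_{\substack{u,v\in G(\lambda)\\ (u,v,Q)\text{ non-trivial}}}h\big(2^mP_{u,v,Q}(\lambda)\big),
\]
regarded as a function of $\lambda$. The contribution of slow triples is measured by
\[
\cS(G)=\max_{Q\in\cQ_m}\ 2^{-m}\int_{\Omega_m}\#\big\{(u,v)\in G(\lambda)^2:(u,v,Q)\text{ is slow at }\lambda\big\}\,d\lambda .
\]
Finally, define a cutoff $\phi_m$ by $\phi_m(\lambda)=\min\{1,\dist(\lambda,\partial I)/(\rho^{1/4}\ell)\}$ on each cell $I$, and $\phi_m=0$ elsewhere. By the Borel--Cantelli lemma,
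\begin{equation}\label{cutoff}
\text{for almost every $\lambda\in\Lambda$ we have $\phi_m(\lambda)=1$ for all large $m$.}
\end{equation}

\begin{prop}\label{first}
Let $G$ be a selection of level $m$, let $Q\in\cQ_m$, and let $h$ be continuous with support in $[-R,R]$. Then
\[
\int\phi_m|\cC(h,Q)|\,d\lambda\lesssim\norm{h}_1+\cS(G)\norm{h}_\infty .
\]
If in addition $\int h=0$, then
\[
\Big|\int\phi_m\,\cC(h,Q)\,d\lambda\Big|\lesssim mR\rho^{\gamma/2}\norm{h}_1+\cS(G)\norm{h}_\infty .
\]
\end{prop}

\begin{proof}
For a non-trivial triple, let $Z(P)$ be the set of real zeros $z$ of $P$ with $\dist(z,\Lambda)\le\rho^4$ and $|P'(z)|\ge\rho/2$. Let $I_z$ be the interval with centre $z$ and radius $\rho^3/|P'(z)|$. On $I_z$ we have $P'=P'(z)(1+O(\rho))$ and $|P|\le2\rho^3$. By Rolle's theorem the intervals $I_z$, $z\in Z(P)$, are disjoint.

Each $I_z$ has length $\gtrsim\rho^3$, so (\ref{density}) applies to it. Consequently, for $\beta>0$,
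\[
\sum_{z\in Z(P),\ |P'(z)|\le\beta}\frac1{|P'(z)|}\ \le\ \rho^{-3}\,\Leb\big\{\lambda\in\Lambda_\rho:|P|\le2\rho^3,\ |P'|\le2\beta\big\}.
\]
We average this over $u$ and $v$. If these are the first $m$ digits of the two series defining $D$, then $P-D$ and $P'-D'$ are $O(m\lambda_1^m)=o(\rho^3)$ on $J$. So (\ref{frostman}) and Lemma~\ref{jets} give, respectively,
\begin{equation}\label{roots}
4^{-m}\sum_{u,v}\sum_{z\in Z(P)}\frac1{|P'(z)|}\lesssim1,\qquad
4^{-m}\sum_{u,v}\sum_{\substack{z\in Z(P)\\|P'(z)|\le\rho^{1/2}}}\frac1{|P'(z)|}\lesssim m\rho^{\gamma/2}.
\end{equation}

Suppose that $\lambda\in\Omega_m$, $|P(\lambda)|\le R2^{-m}$ and $|P'(\lambda)|>\rho$. Then $P$ has a zero $z$ within $2R2^{-m}/\rho$ of $\lambda$. Since this distance and $\ell$ are both $o(\rho^4)$, we have $z\in Z(P)$ and $\lambda\in I_z$. Hence, outside the intervals $I_z$, only slow triples contribute to the integrals in the statement, and their total contribution is at most $\cS(G)\norm{h}_\infty$.

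By a change of variables,
\begin{equation}\label{oneroot}
\int_{I_z}|h(2^mP)|\,d\lambda\lesssim\frac{2^{-m}\norm{h}_1}{|P'(z)|} .
\end{equation}
With the first bound in (\ref{roots}), this proves the first assertion.

Now assume that $\int h=0$. Zeros with $|P'(z)|\le\rho^{1/2}$ are dealt with by (\ref{oneroot}) and the second bound in (\ref{roots}). Let $z$ be one of the other zeros. The weight
\[
w(\lambda)=\phi_m(\lambda)\,\mathbf 1\{u,v\in G(\lambda)\}
\]
is Lipschitz with constant $\rho^{-1/4}\ell^{-1}\asymp2^m\rho^{3/4}$, because $\phi_m$ vanishes at the ends of the cells. If $\lambda\in I_z$ and $h(2^mP(\lambda))\ne0$, then $|\lambda-z|\le2R2^{-m}\rho^{-1/2}$, and therefore
\[
w(\lambda)=w(z)\frac{P'(\lambda)}{P'(z)}+O(R\rho^{1/4}).
\]
The main term contributes nothing, since $\int_{I_z}h(2^mP)P'\,d\lambda=\pm2^{-m}\int h=0$. By (\ref{oneroot}) and (\ref{roots}) the error terms add up to $O(R\rho^{1/4}\norm{h}_1)$. This suffices because $\gamma\le1/4$.
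\end{proof}

\section{Slow triples}\label{slow}

We need large selections for which $\cS(G)$ is small. We start with a crude estimate. For a non-trivial triple, $P=\lambda^jF$ with $j\le(1+\sigma)m$ and $F$ as in Lemma~\ref{remez}. Since $2\lambda_0>1$, for all small $\sigma$ we have
\begin{equation}\label{crude}
\Leb\{\lambda\in J:|P(\lambda)|\le3R2^{-m}\}\lesssim\big(R2^{-m}\lambda_0^{-(1+\sigma)m}\big)^{1/k}\lesssim(2\lambda_0)^{-m/(2k)} .
\end{equation}

\subsection{The transversality range}

In this range no words need to be discarded.

\begin{prop}\label{transversal}
If $\lambda_1\le0.668$ and $\sigma$ is small enough, then the selection $G(\lambda)=\{0,1\}^m$ satisfies
\[
\cS(G)\lesssim R\rho^{(s_0-1)/2}+(2\lambda_0)^{-m/(2k)} .
\]
\end{prop}

\begin{proof}
Shmerkin and Solomyak \cite{SS} showed that a power series with coefficients in $\{-1,0,1\}$ and non-zero constant term has no double zero in $(0,0.668]$. By compactness, there is $c_0>0$ such that $|F|+|F'|\ge2c_0$ on $J$ for all such series $F$.

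Let $j$ be the first index at which $u$ and $v$ differ, and put $F=\lambda^{-j}P$. There is a constant $j_1$ such that $|F|+|F'|\ge c_0$ on $J$ whenever $j\le m-j_1$, because the term $\lambda^{m-j}X_Q$ is then small in $C^1(J)$. The remaining pairs $(u,v)$, including those with $u=v$, number $O(2^m)$. By (\ref{crude}) they contribute $O((2\lambda_0)^{-m/(2k)})$ to $\cS(G)$.

Let $j\le m-j_1$. If $\lambda_0^j\ge\rho^{1/2}$, then the triple is nowhere slow, since slowness would force $|F|+|F'|=o(1)$. Otherwise we use the bound $\Leb\{\lambda\in J:|F|\le\eps\}\lesssim\eps$, which follows from $|F|+|F'|\ge c_0$ and $|F''|\lesssim1$. It shows that the triple is slow on a set of measure $O(R2^{-m}\lambda_0^{-j})$. There are at most $4^m2^{-j}$ pairs with a given $j$, so these pairs contribute
\[
\lesssim R\sum_{j\,:\,\lambda_0^j<\rho^{1/2}}(2\lambda_0)^{-j}\lesssim R\rho^{(s_0-1)/2}.\qedhere
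\]
\end{proof}

\subsection{A Kakeya estimate}

Give the real polynomials of degree at most $d$ the maximum norm of their coefficients. A finite family of them, with repetitions allowed, is \emph{$(r,A)$-spaced} if each ball of radius $t\ge r$ contains at most $At/r$ of its members. We use the following case of a theorem of Zahl \cite{Zahl}.

\begin{thm}[Zahl]\label{zahl}
Fix $d\ge1$, $\eps>0$ and a bounded set of polynomials of degree at most $d$. If $0<r<1$, $A\ge1$, and $\mathcal F$ is an $(r,A)$-spaced family in this set, then the function
\[
\mathbf n(w,z)=\#\{f\in\mathcal F:|z-f(w)|\le r\},\qquad(w,z)\in[-1,1]\times\R,
\]
satisfies $\norm{\mathbf n}_{1+1/d}\lesssim Ar^{-\eps}$.
\end{thm}

In \cite{Zahl} this is proved with $A=1$, for any uniformly smooth family of curves that forbids tangencies of order $d$. The general case follows by splitting $\mathcal F$ into $O(A)$ subfamilies. Estimates of this type were applied to projection problems in \cite{KOV,PYZ}. We need a version that is proportional to the size of $\mathcal F$.

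\begin{cor}\label{kakeya}
In the setting of Theorem~\ref{zahl}, suppose that $A\lesssim1$ and $r$ is small. Then
\[
\sum_{f\in\mathcal F}\int_{-1}^1\big(\#\{\tilde f\in\mathcal F:|f(w)-\tilde f(w)|\le r\}\big)^{1/d}\,dw\lesssim r^{-\eps}\,\#\mathcal F .
\]
\end{cor}

\begin{proof}
Note that $\#\mathcal F\lesssim1/r$. Let $T=\lceil(r\#\mathcal F)^{-1}\rceil$, and form the union of the translates $\mathcal F+c_1,\dots,\mathcal F+c_T$, where the constants $c_i$ are independent and uniform in $[0,1]$.

The number of members of the union in a given ball of radius $t\ge r$ is a sum of independent non-negative variables. Each is $O(t/r)$, and their total mean is at most $2tT\#\mathcal F\lesssim t/r$. By Chernoff's inequality and a union bound over $r^{-O(1)}$ balls, some choice of the $c_i$ makes the union $(r,O(\log(1/r)))$-spaced.

Let $\mathbf n$ be the counting function of $\mathcal F$ at scale $2r$. Applying Theorem~\ref{zahl} to the union, with a smaller $\eps$, and using the superadditivity of $x\mapsto x^{1+1/d}$, we get $T\int\mathbf n^{1+1/d}\lesssim r^{-\eps}$. Thus
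\[
\sum_{f\in\mathcal F}\int_{-1}^1\int_{|z-f(w)|\le r}\mathbf n(w,z)^{1/d}\,dz\,dw\le\int\mathbf n^{1+1/d}\lesssim r^{1-\eps}\#\mathcal F .
\]
In the inner integral, $\mathbf n(w,z)$ is at least the cardinality in the statement.
\end{proof}

\subsection{Outside the transversality range}

We return to an arbitrary interval $J$. Call $u\in\{0,1\}^m$ \emph{bad at} $\lambda\in\Omega_m$ if some triple $(u,v,Q)$ is slow at some point of the cell containing $\lambda$. A selection which contains no bad words has $\cS(G)=0$.

\begin{prop}\label{fewbad}
If $\eta$ is small enough, and $\sigma$ is small enough in terms of $\eta$, then there is $c>0$ such that
\[
\int_\Lambda2^{-m}\#\{u:u\text{ is bad at }\lambda\}\,d\lambda\lesssim2^{-cm}.
\]
\end{prop}

Corollary~\ref{kakeya} shows that a typical curve has at most $2^{\eps m}$ neighbours, whereas we must show that a typical word has no slow partner at all. To close this gap we enlarge the alphabet on a short block of digits, which turns one partner into exponentially many. The enlargement is affordable because both members of a slow pair have almost the same derivative, so we may apply Corollary~\ref{kakeya} to a small part of the family at a time.

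\begin{proof}
Put $r=3R2^{-m}$. Since $\rho\ell\le2^{-m}$, if $u$ is bad at $\lambda$ then some non-trivial triple $(u,v,Q)$ satisfies
\begin{equation}\label{nearslow}
|P(\lambda)|\le2R2^{-m}\qquad\text{and}\qquad|P'(\lambda)|\le2\rho .
\end{equation}
We fix $Q$. It suffices to show that the proportion of such words $u$, integrated over $\Lambda$, is $O(2^{-cm})$, where $c>0$ is independent of $Q$ and of all small $\sigma$. Indeed $\#\cQ_m\le(2L+1)^{\sigma m}$, so we can then sum over $Q$.

\medskip
\emph{Step 1: choice of constants and of a block.}
Choose $a\in(0,1/2)$ so small that the number of vectors in $\{-1,0,1\}^m$ with at most $2am$ non-zero entries is $O((2\lambda_0)^{m/(4k)})$. By (\ref{crude}), after discarding a set of parameters of exponentially small measure, we may assume that $u$ and $v$ in (\ref{nearslow}) differ in more than $2am$ places.

Take $\eta$ so small that
\begin{equation}\label{etasmall}
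m\lambda_1^{am}=o(\rho^B).
\end{equation}
Let $N\ge16/(\eta\gamma)$ be an integer, put $\zeta=a/(2N)$, and assume that $\sigma\le\eta\gamma/16$. Divide the indices $am\le j<m$ into $N$ blocks, each of size at most $m/N$. The words $u$ and $v$ differ in at least $\zeta m$ places of some block.

We may therefore fix a block $S$ and consider only the set $\cB(\lambda)$ of words $u$ which have a \emph{partner} $v$, meaning a word that satisfies (\ref{nearslow}) and differs from $u$ in at least $\zeta m$ places of $S$. Our choices ensure that
\begin{equation}\label{slack}
2^{\#S}R\rho^{\gamma/8}\le2 .
\end{equation}

\medskip
\emph{Step 2: localisation.}
Divide the parameter line into intervals $I$ of length $\rho$. We keep those which contain a point $\lambda_I\in\Lambda$ with $p_{\lambda_I}(\rho,\rho)\le\rho^{1+\gamma/2}$. By Lemma~\ref{jets} and Markov's inequality, the others meet $\Lambda$ in a set of measure $O(m\rho^{\gamma/2})$. Fix an interval $I$ that has been kept.

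By the \emph{jet} of a sequence $y$ we mean the point $(X_y(\lambda_I),X_y'(\lambda_I))$. Let $\mu$ be the law of the jet of a uniformly random sequence in $\{0,1\}^{\mathbb N}$. By (\ref{etasmall}), bounded changes to the digits with index $j\ge am$ move a jet by $o(\rho^B)$.

For each square $\Gamma$ of the $\rho$-mesh, let $\Gamma'$ and $\Gamma''$ be its neighbourhoods of radius $C'\rho$ and $C''\rho$, where $C'$ is a large constant and $C''$ is much larger. Call $\Gamma$ \emph{light} if $\mu(\Gamma'')\le\rho^{1+\gamma/4}$. By (\ref{doubling}), the proportion of words $u\in\{0,1\}^m$ whose jet is not in a light square is at most
\[
\rho^{-1-\gamma/4}\sum_\Gamma\mu(\Gamma'')^2\lesssim\rho^{\gamma/4}.
\]
Let $\cB_\Gamma(\lambda)$ be the set of $u\in\cB(\lambda)$ with jet in $\Gamma$. It remains to prove that
\begin{equation}\label{goal}
\int_I\ \sum_{\Gamma\text{ light}}2^{-m}\#\cB_\Gamma(\lambda)\,d\lambda\lesssim2^{-cm}\rho .
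\end{equation}

\medskip
\emph{Step 3: a larger family of curves.}
Consider words $y$ of length $m$ with digits in $\{0,1,2\}$ on $S$ and in $\{0,1\}$ elsewhere. These are exactly the digitwise sums $u+\omega$, where $u,\omega\in\{0,1\}^m$ and $\omega$ is supported on $S$. If $n_1(y)$ is the number of $j\in S$ with $y_j=1$, then $y$ has $2^{n_1(y)}$ such representations. Let $Y$ be the set of these words with $|n_1(y)-\#S/2|\le\sqrt m$. Counting representations gives
\begin{equation}\label{sizeY}
\#Y\le2^{m+\#S/2+\sqrt m}.
\end{equation}
Let $Y_\Gamma$ be the set of $y\in Y$ with jet in $\Gamma'$. Then $\sum_\Gamma\#Y_\Gamma\lesssim\#Y$.

Put $d=\lceil1/\eta\rceil$. Let $f_y$ be the Taylor polynomial of degree $d$, at $w=0$, of $X_y(\lambda_I+\rho w)$, and define $f^Q$ in the same way from $\lambda^mX_Q$. These polynomials have bounded coefficients. For $|w|\le1$ the error in the Taylor approximation is $O(\rho^{d+1})=o(2^{-m})$.

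We claim that for light $\Gamma$ the family $(f_y)_{y\in Y_\Gamma}$ is $(r,O(1))$-spaced. By (\ref{slack}) it is enough to show that a ball of radius $t\ge r$ contains $f_y$ for
\begin{equation}\label{ballcount}
O\big(1+2^{m+\#S}\,t\rho^{\gamma/8}\big)
\end{equation}
words $y\in Y_\Gamma$.

First let $t\le\rho^B$. Suppose that there are at least two such words, and let $j$ be the first index at which two of them differ. Lemma~\ref{remez}, applied on $I$, gives $\lambda_0^j\rho^k\lesssim t$. By the definitions of $s_0$ and $B$, we have $2^{-j}\lesssim(t\rho^{-k})^{s_0}\le t\rho$. All the words share a prefix of length $j$, so there are at most $2^{\#S}2^{m-j}$ of them. This proves (\ref{ballcount}).

Now let $t>\rho^B$. For the words in question, $X_y(\lambda_I)=f_y(0)$ lies in an interval of length $2t$. Write $y=u+\omega$ and extend $u$ by random digits. This shows that the number of words is at most $2^{m+\#S}\pi$, where $\pi$ is the probability that a random jet lies within $\rho$ of $\Gamma'$ and has its first coordinate in a given interval of length $4t$.

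If $t\ge\rho$, then $\pi\le\mu(\Gamma'')\le t\rho^{\gamma/4}$. If $\rho^B<t<\rho$, we condition on the first $j$ digits, where $\lambda_I^j\asymp\rho/m$. The later digits move the jet by $O(\rho)$. So, if $C''$ is large enough, a prefix can contribute to $\pi$ only if all its continuations have jets in $\Gamma''$. By (\ref{frostman}) and the choice of $q$,
\[
\pi\lesssim\mu(\Gamma'')\,(mt/\rho)^{1-1/q}\le m\,t\rho^{\gamma/4-B/q}\lesssim t\rho^{\gamma/8}.
\]
This proves the claim.

For $x\in Y_\Gamma$ and $\lambda=\lambda_I+\rho w\in I$ define
\[
\cN_\Gamma(x,\lambda)=\#\{y\in Y_\Gamma:|f_x(w)+f^Q(w)-f_y(w)|\le r\}.
\]
We apply Corollary~\ref{kakeya} to the family consisting of all $f_y$ and all $f_y+f^Q$ with $y\in Y_\Gamma$. For light $\Gamma$ and any fixed $\eps>0$ it gives
\begin{equation}\label{fewneighbours}
\int_I\ \sum_{x\in Y_\Gamma}\cN_\Gamma(x,\lambda)^{1/d}\,d\lambda\lesssim2^{\eps m}\rho\,\#Y_\Gamma .
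\end{equation}

\medskip
\emph{Step 4: from one partner to many.}
Fix $\lambda\in I$ and $\Gamma$, and choose a partner $v(u)$ for each $u\in\cB_\Gamma(\lambda)$. For $\omega\in\{0,1\}^m$ supported on $S$, put $x=u+\omega$ and $y=v(u)+\omega$. Call the pair $(u,\omega)$ \emph{typical} if $x,y\in Y$ and there are at least $\zeta m/4$ indices $j\in S$ with $x_j=1$ and $y_j\ne1$.

For each $u$, at least half of the choices of $\omega$ are typical. Indeed, for uniformly random $\omega$, both $n_1(x)$ and $n_1(y)$ are binomial with $\#S\le m/2$ trials, and the number of indices above is binomial with at least $\zeta m$ trials. All three have success probability $1/2$. By Chebyshev's inequality, the three conditions fail with probabilities at most $1/8$, $1/8$ and $o(1)$.

For a typical pair we have $X_x+\lambda^mX_Q-X_y=P_{u,v(u),Q}$. So (\ref{nearslow}) shows that $x,y\in Y_\Gamma$, provided $C'$ is large, and that $y$ is counted by $\cN_\Gamma(x,\lambda)$.

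A given $x$ arises from at most $2^{n_1(x)}$ pairs. If $y$ is given too, then we know $u-v(u)=x-y$, and this determines $u_j$ at every index where $x_j\ne y_j$. Hence a given $(x,y)$ arises from at most $2^{n_1(x)-\zeta m/4}$ typical pairs. Counting typical pairs in two ways,
\[
\tfrac12\,2^{\#S}\,\#\cB_\Gamma(\lambda)\le2^{\#S/2+\sqrt m}\sum_{x\in Y_\Gamma}\min\big\{1,\ 2^{-\zeta m/4}\cN_\Gamma(x,\lambda)\big\}.
\]
We use $\min\{1,t\}\le t^{1/d}$, integrate over $I$, and sum over the light squares. By (\ref{fewneighbours}) and (\ref{sizeY}), the left side of (\ref{goal}) is
\[
\lesssim2^{2\sqrt m}\,2^{-\zeta m/(4d)}\,2^{\eps m}\rho .
\]
Taking $\eps=\zeta/(8d)$ proves (\ref{goal}), with a constant $c$ that does not depend on $\sigma$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{mainproof}

\subsection{The sets $A_n^*$}

Fix $\eta$ as in Proposition~\ref{fewbad}. For large integers $l\le m$ we define a selection $G_{l,m}$ of level $m$.
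\begin{itemize}
\item If $\lambda_1\le0.668$, let $G_{l,m}(\lambda)=\{0,1\}^m$.
\item Otherwise, let $G_{l,m}(\lambda)$ consist of the words of length $m$ which have no prefix of length $j\in[l,m]$ that is bad at $\lambda$.
\end{itemize}
In the second case this is a selection because the cells are nested, and $\cS(G_{l,m})=0$. In both cases $G_{l,m}\subset G_{l,m-1}\times\{0,1\}$ when $m>l$.

Put $\eps_m=((2L+1)e^\kappa)^{-\sigma m}$. We now fix $\sigma$ so small that the results of Section~\ref{slow} apply and that
\[
mR^2\rho^{\gamma/2}+\cS(G_{l,m})\lesssim\eps_m .
\]
For these selections, Proposition~\ref{first} gives the following. If $h$ is continuous and supported in $[-R,R]$, with $\int h=0$ and $\norm{h}_\infty\lesssim1$, then for all $Q\in\cQ_m$,
\begin{equation}\label{two}
\int\phi_m|\cC(h,Q)|\,d\lambda\lesssim\norm{h}_1+\eps_m,\qquad
\Big|\int\phi_m\,\cC(h,Q)\,d\lambda\Big|\lesssim\eps_m .
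\end{equation}

Fix $\alpha\in(0,1/2)$ with $4^\alpha\lambda_1<1$. Given a large $n$, let $l=\lfloor\alpha n\rfloor$, let $m$ be the least integer with $m+\lfloor\sigma m\rfloor\ge n$, and put $b=n-m$. Then $\sigma m-3\le b\le\sigma m$. Define
\[
E_n=G_{l,m}(\lambda)\times\{0,1\}^b,\qquad A_n^*=\{(1-\lambda)X_u(\lambda):u\in E_n\}.
\]
We may assume that $\lambda$ is transcendental, so that distinct words give distinct points. If $\lambda_1\le0.668$, then $A_n^*=A_n(\lambda)$. In general, Proposition~\ref{fewbad} and the Borel--Cantelli lemma give $\#A_n^*=2^n-O(2^{(1-c)n})$ for some $c>0$ and almost every $\lambda\in\Lambda$.

\subsection{Scales above the mean spacing}

We use the kernel $K(x)=\frac32\max\{1-|x|,0\}^2$ and its dilates $K_t(x)=t^{-1}K(x/t)$. We have
\[
\widehat K(\xi)=\frac{6(y-\sin y)}{y^3},\qquad y=2\pi\xi .
\]
Thus $\widehat K(0)=1$ and $\widehat K(\xi)\asymp(1+\xi^2)^{-1}$, while $1-\widehat K(\xi)\asymp\xi^2$ for $|\xi|\le1$. Moreover $\widehat K$ decreases with $|\xi|$, by the elementary inequality $3\sin y\le y(2+\cos y)$ for $y\ge0$.

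For $E\subset\{0,1\}^j$ define the energy
\[
\cE(E,t)=4^{-j}\sum_{u,v\in E}K_t(X_u-X_v)=\int\widehat K(t\xi)\,\Big|2^{-j}\sum_{u\in E}e(\xi X_u)\Big|^2d\xi .
\]
The first expression shows that it increases with $E$. The second shows that, for $t<t'$, the difference $\cE(E,t)-\cE(E,t')$ is non-negative, and does not increase when $E$ is replaced by $E\times\{0,1\}^i$. Put $t_j=2^{-(1-\sigma)j}$.

\begin{lma}\label{energy}
For almost every $\lambda\in\Lambda$ we have $\cE(E_n,t_m)\to\norm{g_\lambda}_2^2$ as $n\to\infty$.
\end{lma}

\begin{proof}
For fixed $t$ and large $n$ we have $\cE(E_n,t_m)\ge\cE(E_n,t)$. Since $2^{-n}\#E_n\to1$, the right side tends to $\int\widehat K(t\xi)|\widehat{g_\lambda}(\xi)|^2d\xi$. Letting $t\to0$ gives the lower bound.

For the upper bound, consider a selection $G=G_{i,j}$ and the function $h=K_{2^jt_j}-K_{2^jt_{j-1}}$. This function satisfies the conditions of (\ref{two}) at level $j$, and $h(0)\lesssim2^{-\sigma j}$. We have
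\[
0\le\cE(G,t_j)-\cE(G,t_{j-1})=\cC(h,0)+2^{-j}\#G\,h(0).
\]
By (\ref{two}), the integral of this quantity against $\phi_j$ is $O(2^{-\sigma j})$. By Markov's inequality, the Borel--Cantelli lemma and (\ref{cutoff}), for almost every $\lambda\in\Lambda$ it is at most $2^{-\sigma j/2}$ for all large $j$ and all admissible $i\le j$.

Put $E^{(j)}=G_{l,j}\times\{0,1\}^{n-j}$ for $l\le j\le m$, and $E^{(l-1)}=\{0,1\}^n$. These sets decrease to $E^{(m)}=E_n$. For large $n$, the properties of the energy give
\[
\cE(E^{(j)},t_j)\le\cE(E^{(j)},t_{j-1})+2^{-\sigma j/2}\le\cE(E^{(j-1)},t_{j-1})+2^{-\sigma j/2}.
\]
Hence $\cE(E_n,t_m)\le\cE(\{0,1\}^n,t_{l-1})+o(1)$. Finally, $K_t$ has Lipschitz constant $O(t^{-2})$. Comparing the finite sums with the infinite series, we find that $\cE(\{0,1\}^n,t_{l-1})\le\norm{g_\lambda}_2^2+O(4^l\lambda_1^n)$. The error tends to zero by the choice of $\alpha$.
\end{proof}

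\subsection{The scale of the mean spacing}

Put $\delta=e^{-\kappa b/4}$ and $T=2^nt_m=2^{b+\sigma m}$. For $s\in\delta\Z\cap[0,n]$, let $\psi_s$ be the even function which equals $1$ on $[0,s]$, vanishes on $[s+\delta,\infty)$, and is linear in between. Its integral is $2s+\delta$. Define
\[
h_s=\psi_s-(2s+\delta)K_T,\qquad
\Delta_s(\lambda)=2^{-n}\sum_{\substack{x,y\in E_n\\x\ne y}}h_s\big(2^n(X_x-X_y)\big).
\]

\begin{lma}\label{fine}
We have $\int\phi_m|\Delta_s|\,d\lambda\lesssim n\delta^3$, uniformly in $s$.
\end{lma}

\begin{proof}
Let $H=K_1-K_T$. We first check that
\begin{equation}\label{majorant}
|\widehat{h_s}|\lesssim n\delta^{-1}\widehat H .
\end{equation}
For $|\xi|\le1/T$ we have $\widehat H(\xi)\asymp T^2\xi^2$. In this range $|\widehat{h_s}(\xi)|\lesssim nT^2\xi^2$, because $h_s$ is even and has integral zero. For $|\xi|\ge1/T$ we have $\widehat H(\xi)\asymp(1+\xi^2)^{-1}$, while $\widehat K(T\xi)\le\widehat K(\xi)$ and $|\widehat{\psi_s}(\xi)|\lesssim\min\{n,\delta^{-1}\xi^{-2}\}$. This proves (\ref{majorant}).

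Let $h$ be either $h_s$ or $H$, and write $\widetilde h(x)=h(2^bx)$. Then $\widetilde h$ satisfies the conditions of (\ref{two}), and $\norm{\widetilde h}_1\lesssim n2^{-b}$. We use the selection $G=G_{l,m}$, and regard $\{-L,\dots,L\}^b$ as a subset of $\cQ_m$ by appending zeros. By (\ref{What}) and Proposition~\ref{split},
\[
\Delta_s=\sum_Q\widehat W(Q)\,\cC(\widetilde h_s,Q)=\sum_Q\widehat U(Q)\,\cC(\widetilde h_s,Q)+\sum_Q\widehat V(Q)\,\cC(\widetilde h_s,Q).
\]
By the first estimate in (\ref{two}), the sum involving $U$ contributes
\[
O\big(\norm{U}_A(n2^{-b}+\eps_m)\big)=O(ne^{-\kappa b})
\]
to $\int\phi_m|\Delta_s|$.

To treat the sum involving $V$, define for a trigonometric polynomial $\Theta$ on $\T^b$
\[
\cI(h,\Theta)=\int\widehat h(\xi)\,\Theta\big(2^n\xi\lambda^m,\dots,2^n\xi\lambda^{n-1}\big)\,2^{-m}\Big|\sum_{u\in G}e(2^n\xi X_u)\Big|^2d\xi .
\]
By Fourier inversion,
\begin{equation}\label{inversion}
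\cI(h,\Theta)=\sum_Q\widehat\Theta(Q)\,\cC(\widetilde h,Q)+\widehat\Theta(0)\,h(0)\,2^{-m}\#G ,
\end{equation}
where the last term comes from the trivial triples. Since $|V|\le\Phi$, we have $|\widehat V(0)|\le e^{-\kappa b}$, and (\ref{majorant}) gives
\[
\Big|\sum_Q\widehat V(Q)\,\cC(\widetilde h_s,Q)\Big|\lesssim|\cI(h_s,V)|+e^{-\kappa b}\lesssim n\delta^{-1}\,\cI(H,\Phi)+e^{-\kappa b}.
\]
The quantity $\cI(H,\Phi)$ is non-negative, so we can integrate it in $\lambda$ without taking absolute values. We apply (\ref{inversion}), the second estimate in (\ref{two}), and the bound $|\widehat\Phi(Q)|\le\widehat\Phi(0)\le e^{-\kappa b}$. This gives
\[
\int\phi_m\,\cI(H,\Phi)\,d\lambda\lesssim e^{-\kappa b}+(2L+1)^b\eps_m\lesssim e^{-\kappa b}.
\]
Since $e^{-\kappa b}=\delta^4$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
There are $O(n/\delta)$ values of $s$ in $\delta\Z\cap[0,n]$, and $\delta$ decays exponentially in $n$. By Lemma~\ref{fine}, the Borel--Cantelli lemma and (\ref{cutoff}), almost every $\lambda\in\Lambda$ satisfies $|\Delta_s(\lambda)|\le\delta$ for all large $n$ and all these $s$. By Lemma~\ref{energy}, for almost every $\lambda\in\Lambda$,
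\[
2^{-n}\sum_{\substack{x,y\in E_n\\x\ne y}}K_T\big(2^n(X_x-X_y)\big)=\cE(E_n,t_m)+O(1/T)=\norm{g_\lambda}_2^2+o(1).
\]
Therefore, uniformly in these $s$,
\[
2^{-n}\sum_{\substack{x,y\in E_n\\x\ne y}}\psi_s\big(2^n(X_x-X_y)\big)=\big(2\norm{g_\lambda}_2^2+o(1)\big)s+O(\delta).
\]

For an arbitrary $s$ in a bounded range, the indicator function of $[-s,s]$ lies between two functions $\psi_{s'}$ with $|s'-s|\le2\delta$; if $s<2\delta$, we use the lower bound $0$. So the same formula holds with this indicator in place of $\psi_s$. Replacing $s$ by $s/(1-\lambda)$ and recalling that $\norm{g_\lambda}_2^2=(1-\lambda)\norm{f_\lambda}_2^2$, we obtain (\ref{poisson}).
\end{proof}

\begin{remark}
The number $0.668$ enters only through Proposition~\ref{transversal}. On any other interval, an exponentially small bound for $\cS(\{0,1\}^m)$, uniform in small $\sigma$, would likewise give (\ref{poisson}) with $A_n^*=A_n(\lambda)$. Proposition~\ref{fewbad} falls short of this, because a few bad words could still form many pairs.
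\end{remark}

The numerical evidence in \cite{BS} points to more than pair correlation. Our argument does not apply to correlations of three or more points, and we end by recording what remains open.

\begin{conj}
For almost every $\lambda\in(1/2,1)$, formula (\ref{poisson}) holds with $A_n^*=A_n(\lambda)$. Moreover, as suggested in \cite{BS}, the gaps between consecutive points of $\{2^n\nu_\lambda([0,x]):x\in A_n(\lambda)\}$ are asymptotically exponentially distributed with mean $1$.
\end{conj}

\end{document}
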